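\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\tr{\operatorname{tr}}
\def\area{\operatorname{area}}

\begin{document}

\title{The abelian sandpile at critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the abelian sandpile on $\Z^2$, a site holding at least four particles sends one to each neighbor. We start from i.i.d.\ integer heights whose law is spread out, meaning that it is close in total variation to its translate by one. Under a moment assumption, we prove that such a sandpile almost surely does not stabilize at its critical density. We also show that the critical density is computable, and that it is the threshold for stabilization on large tori. The main tool is a randomized rounding of quadratic functions, which makes the sandpile uniformly elliptic in law.
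\end{abstract}

\maketitle

\section{Introduction}

Does a sandpile stabilize at its critical density? Levine, Murugan, Peres and Ugurcan \cite{LMPU} showed that the divisible sandpile does not, and presented that model as a first step toward the harder \emph{abelian sandpile}. Their proof rests on knowing both the critical density and the only possible final state. For the abelian sandpile neither is known, except in dimension one. This paper answers the question on $\Z^2$ for all sufficiently spread-out height distributions.

A \emph{sandpile} is a function $s:\Z^2\to\Z$. A positive value counts particles, and a negative value is the depth of a hole. A site $x$ with $s(x)\ge4$ \emph{topples} by sending one particle to each neighbor. Let $u_n(x)$ be the number of times $x$ topples if only the sites of $B_n=\{x\in\Z^2:|x|<n\}$ are allowed to topple. The limit of the increasing sequence $u_n$ is either finite everywhere or infinite everywhere, and accordingly $s$ \emph{stabilizes} or \emph{explodes}. If the heights $s(x)$ are i.i.d.\ with law $\mu$, then by ergodicity one of these outcomes has probability one, and we say that $\mu$ stabilizes or explodes.

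For $t\in\R$ let $\mu_t$ be the law obtained from $\mu$ by adding $\lfloor t\rfloor$ particles, and one more with probability $t-\lfloor t\rfloor$. This raises the density by $t$. Set
\[ t_c(\mu)=\sup\{t:\mu_t\text{ stabilizes}\}. \]
The \emph{critical density} of this family is $\EE s+t_c(\mu)$. We call $\mu$ \emph{flat} if
\[ \sum_{k}|\mu(k+1)-\mu(k)|\le\tau_0\qquad\text{and}\qquad\sum_k|k|^{20}\mu(k)<\infty, \]
where $\tau_0>0$ is an absolute constant fixed in Section~\ref{s.round}. Examples are the uniform law on any long interval and any translate of a binomial or Poisson law of large variance. If $\mu$ is flat then so is every $\mu_t$. Write $\|\mu-\nu\|=\sum_k(1+k^2)|\mu(k)-\nu(k)|$.

\begin{theorem}\label{main}
Let $\mu$ be flat.
\begin{enumerate}[\em(a)]
\item If $\mu$ stabilizes, then so does every law $\nu$ with $\|\mu-\nu\|$ sufficiently small. In particular $\mu_t$ stabilizes if and only if $t<t_c(\mu)$: at critical density the sandpile almost surely explodes.
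\item If $\mu$ explodes, then $u_n(0)/n$ does not tend to $0$ in probability.
\end{enumerate}
\end{theorem}

The order $n$ in (b) is that of the critical divisible sandpile on the two-dimensional torus \cite[Theorem 1.2]{LMPU}.

Some hypothesis on $\mu$ is needed in (a): the constant sandpile $2$ is stable, but it explodes if each height is independently replaced by $4$ with any positive probability \cite{FLP}. Our hypothesis is a real restriction, however. We have not computed $\tau_0$, and a flat law near its critical density must give mass to negative heights. So the theorem does not cover laws on $\{0,\dots,4\}$, or the untranslated Poisson law at its critical density.

\subsection{Deciding stabilization}
The open problem highlighted in \cite{LMPU}, and again in \cite{HJL}, asks for an algorithm that decides whether a given law on $\Z$ stabilizes on $\Z^2$. For flat laws we solve it except exactly at the critical point.

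\begin{theorem}\label{t.alg}
There is an algorithm which takes as input a finitely supported law $\mu$ with rational probabilities and, if it halts, reports correctly whether $\mu$ stabilizes. For flat $\mu$ it halts unless $t_c(\mu)=0$. In particular it halts on every flat law that stabilizes. For flat $\mu$ the number $t_c(\mu)$ can be computed from $\mu$ to any prescribed accuracy.
\end{theorem}

\subsection{The threshold density on a torus}
The \emph{fixed-energy sandpile} on the torus $\Z_N^2$ starts from a constant height $-h$. Particles are dropped at independent uniform sites until the configuration can no longer be stabilized. The average height at that moment is the \emph{threshold density}.

\begin{theorem}\label{t.torus}
If $\mu$ is flat, then the probability that the i.i.d.\ sandpile with law $\mu_t$ stabilizes on $\Z_N^2$ tends to $1$ for $t<t_c(\mu)$ and to $0$ for $t>t_c(\mu)$.

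Moreover, for every sufficiently large integer $h$, the threshold density of the fixed-energy sandpile started from $-h$ converges in probability as $N\to\infty$ to a constant $\rho_c(h)$. The law $\mathrm{Poisson}(h+\rho)-h$ stabilizes on $\Z^2$ if and only if $\rho<\rho_c(h)$.
\end{theorem}

For $h=0$ a law of large numbers for the threshold is conjectured in \cite[Conjecture 2.2]{FLW}. Fey and Meester \cite{FM} point out that the equality of the torus and infinite-volume thresholds is often assumed, but was proved only in dimension one.

\subsection{Proof ideas}
Let $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$. We study the least integer-valued function $v_n$ that vanishes off $B_n$ and satisfies $s+\Delta v_n\le3$ in $B_n$. Unlike $u_n$, it may be negative. Our goal is to show that if $\mu$ stabilizes, then $v_n$ is a bowl of depth of order $n^2$. That property can be certified in a finite disc, so it survives a perturbation of $\mu$ (Section~\ref{s.basics}). There are three steps.

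\begin{itemize}
\item The function $v_n$ can be compared only with integer-valued functions, and rounding a test function to the nearest integer changes its Laplacian by order one. In Section~\ref{s.round} we round in such a way that the error is absorbed by the randomness of the heights. This is the only use of flatness.
\item It follows that $v_n$ behaves in law like a solution of a uniformly elliptic equation. Along a sequence of scales it is H\"older continuous relative to its own size, and that size is at least of order $n$ (Section~\ref{s.reg}).
\item If $\mu$ stabilizes, then H\"older continuity makes the positive part of $v_n$ negligible. So $v_n$ must have dips. Independent dips in many discs add up to a bowl of positive curvature (Section~\ref{s.proof}).
\end{itemize}

\subsection{Related work}
Fey, Meester and Redig \cite{FMR} proved explosion at critical density on $\Z$. On $\Z^2$, Hough, Jerison and Levine \cite{HJL} used harmonic functions modulo $1$ to bound the density of a nonconstant stabilizing law strictly below $3$. Levine \cite{Lev} identified the threshold state of a fixed finite graph in the limit $h\to\infty$, whereas Theorem~\ref{t.torus} fixes $h$ and lets the graph grow. Recent work on the critical divisible sandpile includes \cite{BPS,BP}. We know of no earlier result that determines the behavior of an i.i.d.\ abelian sandpile at a nontrivial critical density on $\Z^d$ with $d\ge2$.

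Viscosity solutions entered the subject with Pegden and Smart \cite{PS}. Bou-Rabee \cite{B} homogenized the random sandpile using the Monge--Amp\`ere quantity of Armstrong and Smart \cite{AS}, and identified the lack of uniform ellipticity as a main obstacle. Lemma~\ref{l.abp} is a version of the Alexandrov estimate used there. The rounding in Section~\ref{s.round} is a substitute for the statistical tilt symmetry of charge-density waves, whose connection with sandpiles goes back to \cite{NM}. Its proof is a coupling counterpart of the Fr\"ohlich--Spencer expansion in neutral charges \cite{FS}, in the spirit of the non-reconstruction theorem of \cite{GS}. It uses the familiar decomposition of a sparse set into islands, as in \cite{DRS}. The related integer-valued bi-Laplacian field is studied in \cite{CDH}. Lemma~\ref{l.size} is an argument of Imry--Ma type \cite{AW}, and the blow-up in Lemma~\ref{l.holder} follows the method of \cite{Sim}.

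\section{Supersolutions and stabilization}\label{s.basics}

In this section $\mu$ is any law with finite variance. For finite $\Lambda\subset\Z^2$ let $\partial\Lambda$ be its outer vertex boundary and $\bar\Lambda=\Lambda\cup\partial\Lambda$. Write $B_n(x)=x+B_n$.

A function $f:\bar\Lambda\to\Z$ is a \emph{supersolution} on $\Lambda$ if $s+\Delta f\le3$ on $\Lambda$. The least action principle \cite{FLP} says that $u_n$ is the least nonnegative supersolution on $B_n$. Likewise, a sandpile on a torus stabilizes if and only if it has a supersolution on the whole torus.

The minimum of two supersolutions is a supersolution. Supersolutions with given boundary values exist, and they are bounded below by the maximum principle. So there is a least one, which we call a \emph{solution}. Minimality gives the following properties. A solution on $\Lambda$ is a solution on every subset of $\Lambda$. It remains a solution if we add an affine function with integer coefficients. If $v$ is a solution and $f$ is a supersolution, then on $\Lambda$
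\begin{equation}\label{e.comp}
v\le f+\max_{\partial\Lambda}(v-f)\qquad\text{and}\qquad 0\le s+\Delta v\le3 .
\end{equation}
For the last lower bound, note that otherwise $v$ could be lowered by $1$ at one site. In particular $|\Delta v|\le|s|+3$.

Let $v_n$ be the solution on $B_n$ with zero boundary values, extended by zero. It is increasing in $s$, and $v_n\le u_n$. Put
\[ M_n^\pm=\max(\pm v_n),\qquad M_n=\max|v_n|. \]
We call $\mu$ \emph{subcritical} if for some $c>0$
\[ \PP\{v_n\le-cn^2\text{ on }B_{n/2}\}\to1, \]
and \emph{supercritical} if the same holds for $-v_n$. A supercritical law explodes, since $v_n\le u_n$. The next lemma shows that a subcritical law stabilizes.

\begin{lemma}\label{l.bowl}
If $\mu$ explodes, then $M_n^-/n^2\to0$ in probability.
\end{lemma}

\begin{proof}
Suppose $M_n^-\ge\eps n^2$ and $n\ge2$. For each $p\in\Z^2$ with $|p|\le\eps n/3$, the function $v_n-p\cdot x$ attains its minimum over $\bar B_n$ at some $y\in B_n$. Subtracting the minimum gives a nonnegative supersolution that vanishes at $y$, so $u_n(y)=0$. For a given $y$, the two coordinates of $p$ lie in intervals whose lengths sum to $\Delta v_n(y)$. So at most $(|s(y)|+4)^2$ slopes lead to $y$. Taking expectations, for each fixed $r$,
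\[ \limsup_n\,\eps^2\,\PP\{M_n^-\ge\eps n^2\}\le C\,\EE\big[(|s(0)|+4)^2;\,u_r(0)=0\big]. \]
The right side tends to $0$ as $r\to\infty$.
\end{proof}

If $G_n$ is the inverse of $-\Delta$ on $B_n$, then \eqref{e.comp} gives $G_n(s-3)\le v_n\le G_ns$. The sum $\sum_xG_n(0,x)$ has order $n^2$, and $\sum_xG_n(0,x)^2=O(n^2)$. By Chebyshev's inequality and Lemma~\ref{l.bowl}, $\mu$ stabilizes if $\EE s<0$ and explodes if $\EE s>3$. So $t_c(\mu)$ is finite.

Given $\kappa>0$, let $P_n(y)$ be the set of $p\in\R^2$ for which $v_n-\frac\kappa2|x|^2-p\cdot x$ attains its maximum over $\bar B_n$ at $y$. Put $P_n(\Lambda)=\bigcup_{y\in\Lambda}P_n(y)$.

\begin{lemma}\label{l.abp}
For $y\in B_n$ we have $\area P_n(y)\le(|s(y)|+3+2\kappa)^2/4$. If $n\ge2$ and $\area P_n(B_n)<\pi\kappa^2n^2/256$, then $v_n\le-\kappa n^2/4$ on $B_{n/2}$.
\end{lemma}

\begin{proof}
Let $w=v_n-\frac\kappa2|x|^2$. If $P_n(y)$ is nonempty, it lies in a rectangle whose two side lengths sum to $-\Delta w(y)$. This gives the first claim. If $v_n(x)>-\kappa n^2/4$ for some $x\in B_{n/2}$, then $w(x)>\max_{\partial B_n}w+\kappa n^2/8$. Hence $P_n(B_n)$ contains the disc $|p|\le\kappa n/16$.
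\end{proof}

\begin{prop}\label{p.crit}
The law $\mu$ is subcritical if and only if
\begin{equation}\label{e.crit}
\EE\big[(|s(0)|+5)^2;\ v_\ell(0)\ge-\kappa\ell^2-2\ell\big]<\kappa^2/64
\end{equation}
for some integer $\ell\ge3$ and rational $\kappa\in(0,1]$. It is supercritical if and only if the same holds with $-v_\ell$ in place of $v_\ell$. Both properties are open with respect to $\|\cdot\|$.
\end{prop}

\begin{proof}
If $\mu$ is subcritical with constant $c$ and $\kappa<c$, then the left side of \eqref{e.crit} tends to $0$ as $\ell\to\infty$.

Conversely, assume \eqref{e.crit}. Suppose that $B_\ell(y)\subset B_n$ and $P_n(y)\neq\emptyset$. Subtracting a suitable integer affine function from $v_n$ gives a solution on $B_\ell(y)$ which vanishes at $y$ and is at most $|x-y|+\frac\kappa2|x-y|^2$. On $\partial B_\ell(y)$ this bound is at most $\kappa\ell^2+2\ell$. By \eqref{e.comp}, the translate by $y$ of the event in \eqref{e.crit} occurs. The sites within distance $\ell$ of $\partial B_n$ contribute $O(n)$ to the expected area of $P_n(B_n)$. So by the first part of Lemma~\ref{l.abp} and the law of large numbers, the hypothesis of its second part holds with probability tending to $1$.

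The same argument applies to $-v_n$. Finally, the integrand in \eqref{e.crit} depends on finitely many heights and is at most $(|s(0)|+5)^2$, so its expectation is continuous in $\mu$.
\end{proof}

\section{Rounding a quadratic function}\label{s.round}

It is convenient to use real heights. Let $\mu$ be flat. To each height add an independent uniform variable on $[0,1)$ and a constant $t$, and call the result $\eta$. The $\eta(x)$ are i.i.d.\ with a density $g$ of total variation at most $\tau_0$, and $\lfloor\eta(x)\rfloor$ has law $\mu_t$. From now on $s=\lfloor\eta\rfloor$, so that $f$ is a supersolution exactly when $\eta+\Delta f<4$. A \emph{quadratic} is a real polynomial of degree at most two. We write $|A|$ for the operator norm of a matrix.

\begin{prop}\label{p.round}
If $\tau_0$ is small enough, then on an extension of the probability space there are a random set $S_0\subset\Z^2$ and events $\Omega_n$ with $\PP(\Omega_n^c)\le Cn^{-31}$ such that the following holds. For every $n$ and every quadratic $h$ with Hessian $A$, there are a field $\eta'$ with the law of $\eta$ and a random $f:\Z^2\to\Z$ such that on $\Omega_n$, writing $e=\eta+\Delta f-\eta'$,
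\begin{enumerate}[\em(a)]
\item $|f-h|\le\sqrt n+|A|n$ on $\bar B_n$;
\item $|e|\le4|A|\one_{S_0^c}$ on $B_n$;
\item $e\ge0$ on $B_n$ if $\tr A\ge|A|/10$, and $e\le0$ on $B_n$ if $\tr A\le-|A|/10$.
\end{enumerate}
Moreover, for $a>0$ the laws of $\eta'+a\one_{B_n\setminus S_0}$ and $\eta$ are within $Can$ in total variation.
\end{prop}

The plan is to write $\eta$ as the sum of $\Delta\Phi$ and a remainder, where the conditional law of $\Phi$ modulo $1$ is invariant under a large space of shifts. At first this space consists of the functions vanishing on a sparse set $S_0$. We enlarge it, scale by scale, to the functions that are affine on each of a family of islands. The scales are
\[ L_{k+1}=L_k^{3/2},\qquad R_k=L_k^{1.1},\qquad Z_k=L_k^{1.2},\qquad Y_k=L_k^{1.3}. \]
We choose first $L_0$ large, then a width $\omega$ large, and last $\tau_0$ small. In \S\S\ref{ss.flatten}--\ref{ss.islands} the constants $c,C$ are independent of these choices.

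\subsection{Making a function affine on islands}\label{ss.flatten}
We apply $\Delta$ to functions on $\R^2$ by the same five-point formula.

\begin{lemma}\label{l.flatten}
For $j<k$ let $\mathcal C_j\subset\Z^2$ be a set of points at mutual distances greater than $Y_j$. Let $h\in C^2(\R^2)$ and $a(x)=\sup_{|y-x|\le L_k}|D^2h(y)|$. There is $\tilde h\in C^2(\R^2)$ such that
\begin{enumerate}[\em(i)]
\item $\tilde h$ is affine on the disc of radius $2R_j$ about each point of $\mathcal C_j$;
\item $|D^2\tilde h(x)|\le2a(x)$ and $|\tilde h(x)-h(x)|\le L_k^2\,a(x)$;
\item if $h$ is a quadratic with $\tr D^2h\ge|D^2h|/10$, then $\Delta\tilde h\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{zone of level $j$} is a closed disc of radius $Z_j$ about a point of $\mathcal C_j$. Zones of the same level are far apart. We modify $h$ inside the zones, in order of decreasing level. To describe one modification, take the center to be $0$ and write $R=R_j$, $Z=Z_j$.

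\emph{Step 1.} We construct $W\in C^2$ which vanishes for $|x|\le3R$ and satisfies, for an absolute constant $c_1>0$,
\begin{equation}\label{e.W}
\begin{gathered}
|D^2W|\le3,\qquad \Delta W\ge c_1\one_{|x|\ge5R},\\
\inf_{\mathcal Z}\Delta W\ge c_1\sup_{\mathcal Z}|D^2W|\quad\text{for every zone $\mathcal Z$ of level below $j$.}
\end{gathered}
\end{equation}
The point is to keep the edge of $\{W=0\}$ away from the smaller zones. Fix a smooth $0\le\beta\le1$ supported in $|x|\le\frac12$ with $\beta(0)=1$. Start from $\rho(x)=|x|-3R$. For $i=j-1,\dots,0$ in turn, and each $z\in\mathcal C_i$ with $|\rho(z)|\le10Z_i$, subtract $20Z_i\beta((x-z)/Y_i)$ from $\rho$.

At the end $|\rho(z)|\ge9Z_i$ for every $z\in\mathcal C_i$. So on each smaller zone $\rho$ has constant sign and varies by a factor of at most $2$. On the support of a subtracted bump of level $i$ we have $|\rho|\le2Y_i$. Hence the sum $\sigma$ of the subtracted bumps satisfies
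\[ 0\le\sigma\le R,\qquad|\nabla\sigma|+|\rho||D^2\sigma|\le\eps':=C\sum_iZ_i/Y_i, \]
and $\eps'$ is small when $L_0$ is large.

Let $W=F(\rho)$, where $F$ is the $C^2$ function with $F(r)=0$ for $r\le0$ and $F''(r)=\min(r/R,1)$ for $r\ge0$. Since $0\le F'(r)\le rF''(r)$ and $|x|$ is convex,
\[ |D^2W|\le3F''(\rho),\qquad\partial_i^2W\ge F''(\rho)\big((\partial_i\rho)^2-\eps'\big). \]
Now $\Delta W(x)=\sum_{i}\int_{-1}^1(1-|r|)\,\partial_i^2W(x+re_i)\,dr$. For $|x|\ge2R$ the gradient of $\rho$ is close to $x/|x|$ on both segments of integration. On one segment $|\partial_i\rho|\ge\frac12$, and it contributes at least $cF''(\rho(x)+\frac14)$. The other can contribute a negative amount only if $|\partial_i\rho|\le\frac14$ on all of it, and then it contributes at least $-\eps'F''(\rho(x)+\frac14)$. Thus $\Delta W\ge cF''(\rho)$, and \eqref{e.W} follows.

\emph{Step 2.} Let $h$ denote the current function, $\lambda$ its tangent plane at $0$, and $a$ the supremum of $|D^2h|$ on the zone. Take a smooth function $0\le\chi\le1$ of $\log|x|$, equal to $0$ for $|x|\le10R$ and to $1$ for $|x|\ge Z/4$, with
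\[ |x||\nabla\chi|+|x|^2|D^2\chi|\le\eps_j:=C/\log L_j. \]
Take a cutoff $\chi_1$ at scale $Z$, equal to $1$ for $|x|\le Z/2$ and to $0$ for $|x|\ge3Z/4$. With $C_1$ a large absolute constant, replace $h$ by
\[ h^*=\lambda+\chi(h-\lambda)+C_1\eps_ja\,\chi_1W . \]
Then $h^*=h$ for $|x|\ge3Z/4$, and $h^*$ is affine for $|x|\le3R$. On the zone, $|D^2h^*|\le(1+C\eps_j)a$ and $|h^*-h|\le CaZ^2$. Since $\sum_j\eps_j$ is small and $\sum_{j<k}Z_j\ll L_k$, this gives (ii). Nothing changes in a zone on which $h$ is already affine. So the later levels shrink the affine disc by at most $\sum_{i<j}2Z_i<R$, which gives (i).

\emph{Step 3.} For (iii) we show inductively that just before level $j$ is treated,
\begin{equation}\label{e.cone}
\Delta h\ge0\text{ everywhere},\qquad\inf_{\mathcal Z}\Delta h\ge\theta\sup_{\mathcal Z}|D^2h|
\end{equation}
for all zones $\mathcal Z$ of level at most $j$. Here $\theta$ starts at $\theta_0=\min(\frac1{10},\frac{c_1}6)$ and decreases by $C\eps_j$ at level $j$, so it stays above $\theta_0/2$.

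Consider a smaller zone $\mathcal Z$. Together with its unit neighborhood, it lies in one of three regions.

In $\{|x|<10R\}$, the function $h^*-\lambda$ is a nonnegative multiple of $W$, and \eqref{e.W} applies.

In $\{5R<|x|<Z/2\}$ we have $\Delta h\ge\theta a$. With $\chi_-=\inf_{\mathcal Z}\chi$, the product rule gives on $\mathcal Z$
\[ \Delta h^*\ge a\big(\theta\chi_-+(c_1C_1-C)\eps_j\big),\qquad|D^2h^*|\le a\big(\chi_-+(3C_1+C)\eps_j\big), \]
with $C$ independent of $C_1$. For large $C_1$ the first bound is at least $\theta$ times the second.

In $\{|x|>Z/4\}$, either nothing changes on $\mathcal Z$, or $\mathcal Z$ lies inside the zone being treated. In the latter case, evaluating $\Delta h$ at the center of $\mathcal Z$ gives $\theta a\le2\sup_{\mathcal Z}|D^2h|$. Both $\Delta h$ and $D^2h$ change by at most $C\eps_ja$, so $\theta$ decreases by at most $C\eps_j$.

The same three cases, applied to a single point, give $\Delta h^*\ge0$.
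\end{proof}

\subsection{Decomposing the heights}
Let $\gamma(r)=\omega^{-1}\cos^2(\pi r/2\omega)$ on $[-\omega,\omega]$. This is a probability density with $\int(\gamma')^2/\gamma=\pi^2/\omega^2$. If $\Pi$ is a finite product of copies of $\gamma$, then Cauchy--Schwarz bounds its derivative in any direction $\mathbf a$:
\begin{equation}\label{e.fisher}
\int|\partial_{\mathbf a}\Pi|\le\frac\pi\omega\|\mathbf a\|_2 .
\end{equation}

Let $g_-(r)=\inf_{|r'-r|\le\omega+4}g(r')$ and $\delta=1-\int g_-$. Then $\delta\le2(\omega+4)\tau_0$. Take independent variables $U_x$, uniform on $[0,1)$, and $\xi_x$, with density $\gamma$. Declare each site \emph{bad} independently with probability $\delta$. At a good site set
\[ \eta(x)=\zeta_x+\xi_x+\Delta U(x), \]
where $\zeta_x$ is independent with density $g_-/(1-\delta)$. At a bad site draw $\eta(x)$ from the density $\big(g-g_-(\cdot-\xi_x-\Delta U(x))\big)/\delta$, which is nonnegative because $|\xi_x+\Delta U(x)|\le\omega+4$. Given $U$ and $\xi$, the $\eta(x)$ are i.i.d.\ with density $g$, as required.

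Let $S_0$ consist of the bad sites and their neighbors. Then
\begin{equation}\label{e.decomp}
\eta=\eta_0+\xi\one_{S_0^c}+\Delta(U\one_{S_0^c}),
\end{equation}
where, given $\eta_0$ and the bad sites, the variables $U_x,\xi_x$ for $x\notin S_0$ are independent with their original laws.

\subsection{Removing islands}\label{ss.islands}
We define sets $S_0\supset S_1\supset\cdots$. An \emph{island of level $k$} is a nonempty set $I\subset S_k$ of diameter at most $L_k$, at distance greater than $Y_k$ from $S_k\setminus I$. Its \emph{center} $z$ is its lexicographically first point.

To each of the three integer-valued functions $\alpha=1$, $x_1-z_1$, $x_2-z_2$ we assign $J_k\ge c\log L_k$ radii of the form $r=8^iL_k$, with $i\ge1$ and $3r\le R_k$. All $3J_k$ radii are distinct. For each radius toss an independent coin that fails with probability $\delta_1=C_2/\omega$, where $C_2$ is chosen below. The island is \emph{removed} if each $\alpha$ has a successful coin. Let $S_{k+1}$ be $S_k$ minus the removed islands.

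\begin{lemma}\label{l.sparse}
$\PP\{0\in S_k\}\le L_k^{-100}$ for all $k$.
\end{lemma}

\begin{proof}
Call this probability $p_k$. Attach the coins of every level to all sites in advance, each island using those at its center. By induction, the event $x\in S_k$ depends only on the bad sites and coins within distance $L_k/4$ of $x$. If $x\in S_k$ lies in no island, then there is $y\in S_k$ with $L_k/2<|y-x|\le2Y_k$. Hence
\[ p_{k+1}\le CY_k^2p_k^2+3\delta_1^{J_k}. \]
Choose $\omega$ so that $3\delta_1^{J_k}\le L_k^{-200}$ for all $k$, and then $\tau_0$ so that $p_0\le5\delta\le L_0^{-100}$. The claim follows by induction.
\end{proof}

Next we use the coins to sample $\xi$. Fix a smooth $\beta_1$ equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. For an island $I$ of level $k$ and a radius $r$ assigned to $\alpha$, apply Lemma~\ref{l.flatten} to $\alpha(x)\beta_1((x-z)/r)$, with $\mathcal C_j$ the centers of the removed islands of level $j<k$. Call the result a \emph{bump} $b$. By (i) and (ii),
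\begin{itemize}
\item $b=\alpha$ on $I$, $b=0$ for $|x-z|\ge R_k$, and $|b|\le CR_k$;
\item $b$ is affine within $2R_j$ of the center of each removed island of level $j<k$;
\item $E_b=\{x\in\Z^2:\Delta b(x)\ne0\}$ lies in $\{r/2\le|x-z|\le3r\}$;
\item $|\Delta b|\le C/r$, and hence $\|\Delta b\|_2\le C$.
\end{itemize}

The sets $E_b$, over all islands of all levels, are disjoint from each other and from $S_0$. Within one level they lie in disjoint annuli. Now let $b$ have level $k$, and let $x$ lie in $S_0$ or in $E_{b'}$ for a bump $b'$ of level $j<k$. Put $x'=x$ in the first case, and let $x'$ be the center for $b'$ in the second. If $x'\in S_k$, then $x$ is within $L_k$ of $S_k$, whereas $E_b$ is at distance at least $3L_k$ from $S_k$. Otherwise $x'$ belongs to a removed island of some level $i<k$, with $i\ge j$ in the second case. Then $x$ is within $R_i+L_i$ of the center of that island, so $\Delta b(x)=0$.

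Let $\Pi$ be the density of $\xi$ on $E_b$. By \eqref{e.fisher}, the function $y\mapsto\inf_{0\le t\le1}\Pi(y+t\Delta b)$ has integral at least $1-\delta_1$ for a suitable absolute $C_2$. Scale it down to a function $\Pi_-$ with integral exactly $1-\delta_1$. Then $\Pi\ge\int_0^1\Pi_-(\cdot-t\Delta b)\,dt$. So we may sample $\xi$ on $E_b$ as follows. If the coin of $b$ succeeds, set
\[ \xi=\xi'+T_b\,\Delta b, \]
where $\xi'$ has density $\Pi_-/(1-\delta_1)$ and $T_b$ is independent and uniform on $[0,1)$. If the coin fails, sample from the normalized remainder of $\Pi$. Each $b$ is determined by $S_0$ and the coins of lower levels, and $E_b$ has not been sampled before. So proceeding level by level, and sampling the unused sites independently, gives $\xi$ its correct conditional law.

For each removed island select one successful bump for each $\alpha$. Let
\[ \Phi_k=U\one_{S_0^c}+\sum_bT_b\,b, \]
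where the locally finite sum is over the selected bumps of level below $k$. By \eqref{e.decomp},
\begin{equation}\label{e.Phi}
\eta=\eta_k+\Delta\Phi_k,
\end{equation}
and given $\eta_k$, the bad sites and the coins, the coefficients $U_x,T_b$ of $\Phi_k$ are i.i.d.\ uniform on $[0,1)$.

Let $\mathcal H_k$ be the space of finitely supported real functions on $\Z^2$ that vanish on $S_k$ and agree with an affine function on each removed island of level below $k$.

\begin{lemma}\label{l.shift}
For each $\psi\in\mathcal H_k$ there is a measure-preserving change of the coefficients that turns $\Phi_k$ into a function $\Phi_k'\equiv\Phi_k+\psi\pmod1$.
\end{lemma}

\begin{proof}
For $k=0$, add $\psi(x)$ to $U_x$ modulo $1$. Let $\psi\in\mathcal H_{k+1}$. The three selected bumps of an island span the affine functions on it. So $\psi=\psi_1+\sum c_bb$, where $\psi_1\in\mathcal H_k$ and the sum is over finitely many selected bumps of level $k$. Replace $T_b$ by $T_b+c_b-n_b\in[0,1)$ with $n_b\in\Z$. It remains to shift $\Phi_k$ by $\psi_1+\sum n_bb$ modulo $1$. A bump $b$ is integer-valued on its own island $I$, so $b\equiv b\one_{I^c}\pmod1$, and $b\one_{I^c}\in\mathcal H_k$. Apply the inductive hypothesis for each fixed value of the level $k$ coefficients. The resulting map preserves measure by Fubini's theorem.
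\end{proof}

\subsection{Proof of Proposition~\ref{p.round}}
For $n<L_0^2$ take $\Omega_n=\emptyset$. Otherwise let $k$ be largest with $L_k\le\sqrt n$, and let $\Omega_n=\{S_k\cap\bar B_n=\emptyset\}$. Since $L_k>n^{1/3}$, Lemma~\ref{l.sparse} gives $\PP(\Omega_n^c)\le Cn^{-31}$. Off $\Omega_n$ set $\eta'=\eta$.

Obtain $\tilde h$ from Lemma~\ref{l.flatten}, using the centers of the removed islands of level below $k$. If $\tr A<0$, apply the lemma to $-h$ and change the sign. Let $D$ be the union of $\bar B_n$ with those removed islands of level below $k$ that meet it. On $\Omega_n$ we have $\tilde h\one_D\in\mathcal H_k$. Apply Lemma~\ref{l.shift} with $\psi=-\tilde h\one_D$, and set
\[ \eta'=\eta_k+\Delta\Phi_k',\qquad f=\tilde h\one_D+\Phi_k'-\Phi_k. \]
Then $f$ is integer-valued, $(\eta',S_0)$ has the law of $(\eta,S_0)$ by \eqref{e.Phi}, and $e=\Delta\tilde h$ on $B_n$. Each site is in the support of at most three selected bumps of each level, so $|\Phi_k'-\Phi_k|\le1+C\sum_{j<k}R_j\le L_k$. Now (a)--(c) follow from Lemma~\ref{l.flatten}, since every point of $S_0\cap B_n$ lies in a removed island. The total variation bound follows from \eqref{e.decomp} and \eqref{e.fisher} by shifting $\xi$. \qed

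\section{Regularity of solutions}\label{s.reg}

We keep the setting of Section~\ref{s.round}. Constants may now depend on the law of $\eta$. Write $\|\cdot\|_p$ for the $L^p(\PP)$ norm, and set
\[ m_n=\|M_n\|_{10},\qquad m_{1/2}=0. \]

\begin{lemma}\label{l.compare}
Let $q$ be a quadratic whose Hessian satisfies $\tr A\le-|A|/10$, and fix a sign $\pm$. There is a function $v'$ with the law of $v_n$ such that on $\Omega_n$, every solution $v$ on $B_n$ satisfies
\[ \pm v-q\le\max_{\partial B_n}(\pm v-q)\pm v'+2(\sqrt n+|A|n)\quad\text{on }B_n. \]
\end{lemma}

\begin{proof}
Apply Proposition~\ref{p.round} to $h=\pm q$, and let $v'$ be the function $v_n$ for $\eta'$. For the plus sign, $e\le0$, so $v'+f$ is a supersolution for $\eta$. For the minus sign, $e\ge0$, so $v-f$ is a supersolution for $\eta'$. Now use \eqref{e.comp}.
\end{proof}

\begin{lemma}\label{l.size}
$m_n\ge cn$ for all large $n$.
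\end{lemma}

\begin{proof}
Apply Proposition~\ref{p.round} to $h=a(|x|^2-n^2)$ with $a=c'/n$. For small $c'$, the law of $\eta''=\eta'+8a\one_{B_n\setminus S_0}$ is within $\frac14$ of that of $\eta$. Let $v''$ be the function $v_n$ for $\eta''$. On $\Omega_n$ the function $v''+f$ is a supersolution for $\eta$, so $v_n(0)\le v''(0)-c'n+O(\sqrt n)$. Hence $2\,\PP\{M_n\ge c'n/3\}+\frac14\ge\PP(\Omega_n)$ for large $n$.
\end{proof}

\subsection{Touching by quadratics}
Let $K_\ell^\pm(y)$ be the supremum of $\ell^2|A|$ over all symmetric $A$ with $\tr A\le-|A|/5$ that have the following property: for some solution $v$ on $B_\ell(y)$ and some quadratic $q$ with Hessian $A$, the function $\pm v-q$ attains its maximum over $\bar B_\ell(y)$ at $y$. We take $\sup\emptyset=0$. This quantity measures the failure of ellipticity at scale $\ell$. It depends only on the heights in $B_\ell(y)$. Comparing Laplacians at $y$ gives
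\begin{equation}\label{e.Ktriv}
K^\pm_\ell(y)\le5\ell^2(|s(y)|+3).
\end{equation}
Let $K_\ell=\max(K_\ell^+,K_\ell^-)$. A bar, as in $\bar K_\ell$, denotes the maximum over $y\in B_\ell$.

Call a smooth function $\varphi$ a \emph{barrier at $y$ of scale $\ell$} if $A=D^2\varphi(y)$ satisfies $\tr A\le-|A|/3$, and $|D^2\varphi-A|\le|A|/100$ within distance $2\ell$ of $y$. In that disc $\varphi$ lies below the tangent quadratic with Hessian $A+\frac{|A|}{100}I$. So if $v$ is a solution on $B_\ell(y)$ and $\pm v-\varphi$ is maximal over $\bar B_\ell(y)$ at $y$, then
\begin{equation}\label{e.barrier}
K_\ell^\pm(y)\ge\tfrac12\ell^2|D^2\varphi(y)|.
\end{equation}

In the rest of this section and in the next, $\ell$ and $n$ are powers of $2$.

\begin{lemma}\label{l.K}
We have $\|\bar K_\ell\|_{10}\le C(m_{\ell/2}+\ell)$. Moreover, if $a_\ell\ge c\ell$ and $\EE M^\pm_{\ell/2}/a_\ell\to0$ along a sequence $\ell\to\infty$, then $\bar K^\pm_\ell/a_\ell\to0$ in probability along that sequence.
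\end{lemma}

\begin{proof}
By \eqref{e.Ktriv} we may assume that $\ell$ is large. Fix a bounded number of sites $x$ such that every $y\in B_\ell$ is within $\ell/8$ of one of them. Let $\Omega$ be the intersection of the translates of $\Omega_{\ell/2}$ by these sites.

Let $T\ge\ell^{2/3}$, and suppose that $y,v,q,A$ are as in the definition of $K_\ell^\pm(y)$, with $y\in B_\ell$ and $T\le\ell^2|A|<2T$. Take $x$ within $\ell/8$ of $y$, and put $B=B_{\ell/2}(x)$ and $q_1(z)=q(z)+|A||z-y|^2/100$. Then
\[ (\pm v-q_1)(y)\ge\max_{\partial B}(\pm v-q_1)+T/1000. \]
The Hessian $A_1$ of $q_1$ satisfies $\tr A_1\le-|A_1|/10$ and $|A_1|\le3T/\ell^2$. After subtracting an integer linear function from $\pm v$ and $q_1$, and a constant from $q_1$, we may assume $|\nabla q_1(x)|\le1$ and $q_1(x)=0$. The set of quadratics with these four properties has a deterministic subset of size $C(1+\ell/T)^2$ that approximates every member within $T/10^4$ on $\bar B$. Apply Lemma~\ref{l.compare} in $B$ to each member of this subset. On $\Omega$, one of the resulting copies of $M^\pm_{\ell/2}$ is at least $cT$. Summing over dyadic ranges of $\ell^2|A|$,
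\[ \PP\{\bar K_\ell^\pm>T,\ \Omega\}\le C(1+\ell/T)^2\sum_{i\ge0}\PP\{M^\pm_{\ell/2}\ge c2^iT\}. \]
Markov's inequality now gives the second claim. Integrating over $T\ge\ell$ gives $\|\bar K_\ell\one_\Omega\|_{10}\le C(m_{\ell/2}+\ell)$. Finally, by \eqref{e.Ktriv} and the twentieth moment,
\[ \|\bar K_\ell\one_{\Omega^c}\|_{10}\le C\ell^{2}\,\ell^{2/20}\,\ell^{-31/20}\le C\ell.\qedhere \]
\end{proof}

\subsection{H\"older continuity}
Define
\[ \Theta_n=\max_{y\in B_n,\ \ell\le n}(n/\ell)^{2/3}\big(K_\ell(y)+|s(y)|+3\big),\qquad d(x)=(n+1-|x|)^+. \]

\begin{lemma}\label{l.holder}
There are absolute constants $C$ and $\beta>0$ such that for every sandpile and all $x,y\in\Z^2$,
\[ |v_n(x)|\le C\Theta_n\Big(\frac{d(x)}n\Big)^{1/2},\qquad|v_n(x)-v_n(y)|\le C\Theta_n\Big(\frac{|x-y|}n\Big)^{\beta}. \]
\end{lemma}

\begin{proof}
Let $\varphi(x)=C_3\Theta_nn^{-1}\big((n+L)^2-|x|^2\big)^{1/2}$, with large constants $L$ and $C_3$ chosen in that order. Suppose $\pm v_n-\varphi$ has a positive maximum over $\bar B_n$, necessarily at some $y\in B_n$. Put $d'=n+L-|y|$ and choose $\ell\in(d'/2L,d'/L]$. Then $\ell\ge1$ and $B_\ell(y)\subset B_n$. The concave function $\varphi$ is a barrier at $y$ of scale $\ell$, and
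\[ \ell^2|D^2\varphi(y)|\ge c(L)C_3\Theta_n(\ell/n)^{1/2}. \]
For large $C_3$ this contradicts \eqref{e.barrier} and the definition of $\Theta_n$. So $|v_n|\le\varphi$, which is the first bound.

For the second bound we use a Liouville theorem. Let $\mathcal M(A)=2\tr A^+-\tr A^-$ be the Pucci operator. There is $\beta\in(0,\frac12)$ such that a continuous function $w$ on $\R^2$ with $|w(z)|\le|z|^\beta$ is constant whenever $\mathcal M(D^2w)\ge0$ and $\mathcal M(-D^2w)\ge0$ in the viscosity sense. This follows by scaling from the Krylov--Safonov estimate \cite[Proposition 4.10]{CC}.

Suppose the second bound fails for this $\beta$. Then there is a sequence of sandpiles and radii along which
\[ H:=\max_{x\ne y}\frac{|v_n(x)-v_n(y)|}{(|x-y|/n)^\beta}\quad\text{satisfies}\quad H/\Theta_n\to\infty. \]
Let $x,y$ attain the maximum and put $r=|x-y|$. The first bound gives $H\le C\Theta_n(1+d(x)/r)^\beta$, so $d(x)/r\to\infty$. The functions
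\[ z\mapsto\frac{v_n(x+rz)-v_n(x)}{H(r/n)^\beta},\qquad z\in r^{-1}\Z^2, \]
have $\beta$-H\"older constant $1$, vanish at $0$, and have modulus $1$ at a unit vector. Along a subsequence they converge locally uniformly to a nonconstant $w$ with $|w(z)|\le|z|^\beta$, and $r$ is either constant or tends to infinity.

If $r$ is constant, then $w$ is discrete harmonic, because $|\Delta v_n|\le\Theta_nn^{-2/3}$ in $B_n$. This is impossible for a nonconstant function of sublinear growth.

If $r\to\infty$, suppose that $\pm w-q$ has a strict local maximum, where $q$ is a quadratic whose Hessian has $\tr A<-|A|/5$. The approximating functions have nearby maxima. So there is a fixed $\eps>0$ such that, for $\ell\in(\eps r/2,\eps r]$ and some $y'\in B_n$,
\[ (\ell/r)^2H(r/n)^\beta|A|\le K_\ell(y')\le\Theta_n(r/n)^{\beta}. \]
This contradicts $H/\Theta_n\to\infty$. Since $\tr A\ge-|A|/5$ implies $\mathcal M(A)\ge0$, the Liouville theorem shows that $w$ is constant, again a contradiction.
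\end{proof}

\subsection{Record scales}
Call $n$ a \emph{record scale} if $m_\ell\le(\ell/n)^{9/10}m_n$ for all $\ell\le n$. By Lemma~\ref{l.size} there are infinitely many. Covering $B_n$ by $C(n/\ell)^2$ translates of $B_\ell$ and using Lemma~\ref{l.K}, we get for every $n$
\[ \|\Theta_n\|_{10}\le C\sum_{\ell\le n}(n/\ell)^{2/3+1/5}(m_{\ell/2}+\ell). \]
Since $\frac23+\frac15<\frac9{10}$, it follows that for each fixed $\theta\in2^{\Z}$,
\begin{equation}\label{e.record}
\|\Theta_{\theta n}\|_{10}\le C_\theta\,m_n\qquad\text{for all large record scales }n.
\end{equation}
For $\theta\le2$ this is immediate. Larger $\theta$ follow by induction, because $m_{\ell}\le C\|\Theta_{\ell}\|_{10}$ by Lemma~\ref{l.holder}. In particular $M_{\theta n}/m_n$ and $\bar K_{\theta n}/m_n$ are bounded in $L^{10}$. Combining this with Lemma~\ref{l.K}, we have along record scales, for either sign:
\begin{equation}\label{e.transfer}
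\begin{gathered}
\text{if }M^\pm_{\theta n}/m_n\to0\text{ in probability for every }\theta,\\
\text{then }\|\bar K^\pm_{\theta n}\|_5=o(m_n)\text{ for every }\theta.
\end{gathered}
\end{equation}
The next lemma shows that $m_n$ is not carried by rare events.

\begin{lemma}\label{l.typical}
For some $\theta\in2^{\Z}$, the ratio $M_{\theta n}/m_n$ does not tend to $0$ in probability along record scales.
\end{lemma}

\begin{proof}
Suppose otherwise. Fix a large power of two $k$ and put $\ell=n/k$. Let $K^*$ be the maximum of $\min(K_\ell(y),K_\ell(y'))$ over $y,y'\in B_n$ with $|y-y'|\ge10\ell$. Independent nonnegative variables satisfy $\EE\min(X,X')^{10}\le\EE X^5\,\EE X'^5$. Covering $B_n$ by translates of $B_\ell$ and using \eqref{e.transfer}, we get
\[ \|K^*\|_{10}\le C_k\|\bar K_\ell\|_5=o(m_n). \]

Let $z$ maximize $K_\ell$ over $B_n$, so that $K_\ell(z)\le k^{-2/3}\Theta_n$. With large constants $L$ and $C_4$, define
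\[ \varphi(x)=-\frac{2K^*}{\ell^2}|x|^2-C_4k^{-2/3}\Theta_n\Big(\frac{|x-z|^2}{\ell^2}+L^2\Big)^{1/4}. \]
The Hessian of $(|x|^2+L^2)^{1/4}$ has one eigenvalue $\lambda=\frac12(|x|^2+L^2)^{-3/4}$, and the other lies in $[-\lambda/2,\lambda]$. So for large $L$ the function $\varphi$ is a barrier of scale $\ell$ at every point. Moreover $\frac12\ell^2|D^2\varphi(y)|>K_\ell(y)$ for every $y\in B_n$. Indeed, the first term of $\varphi$ accounts for $|y-z|\ge10\ell$, where $K_\ell(y)\le K^*$, and the second accounts for $|y-z|<10\ell$.

By \eqref{e.barrier}, the maximum of $\pm v_n-\varphi$ over $\bar B_n$ is therefore attained at a point with $|y|>n-\ell$. There $|v_n|\le Ck^{-1/2}\Theta_n$ by Lemma~\ref{l.holder}. Adding the oscillation of $\varphi$,
\[ M_n\le Ck^2K^*+Ck^{-1/6}\Theta_n. \]
By \eqref{e.record} this gives $m_n\le o(m_n)+Ck^{-1/6}m_n$, which is false for large $k$.
\end{proof}

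\section{Proof of Theorem \ref{main}}\label{s.proof}

\begin{prop}\label{p.main}
If $\mu$ is flat and $u_n(0)/n\to0$ in probability, then $\mu$ is subcritical.
\end{prop}

This implies Theorem~\ref{main}. A stabilizing flat law satisfies the hypothesis, subcriticality is open by Proposition~\ref{p.crit}, and subcritical laws stabilize. Since $t\mapsto\mu_t$ is continuous, $\mu_{t_c}$ explodes. Part (b) is the contrapositive of the proposition.

\begin{proof}
We verify the hypothesis of Lemma~\ref{l.abp}. In Steps 1--3, limits are taken along record scales $n$.

\emph{Step 1: the positive part is negligible.} Fix $\theta$ and $\eps$, and let $\ell=\theta n$. If $M^+_\ell\ge2\eps m_n$ and $\Theta_\ell\le m_n/\eps$, then by Lemma~\ref{l.holder} we have $v_\ell\ge\eps m_n$ at $c(\eps)\ell^2$ sites or more. For $x\in B_\ell$ we have $v_\ell(x)\le u_\ell(x)$, which is stochastically dominated by $u_{2\ell}(0)$. By Markov's inequality and \eqref{e.record},
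\[ \PP\{M_\ell^+\ge2\eps m_n\}\le C_\theta\,\eps+C(\eps)\,\PP\{u_{2\ell}(0)\ge\eps m_n\}. \]
The last probability tends to $0$, since $m_n\ge cn$. As $\eps$ is arbitrary, $M^+_{\theta n}/m_n\to0$ in probability. So by \eqref{e.transfer},
\begin{equation}\label{e.nocaps}
\|\bar K^+_{\theta n}\|_5=o(m_n)\qquad\text{for every }\theta.
\end{equation}

\emph{Step 2: there are dips at every slope.} By Lemma~\ref{l.typical} and Step 1, there are $\theta,\eps>0$ and a subsequence of record scales along which
\[ \PP\{M_\ell^-\ge3H\}\ge\eps,\qquad\text{where }\ell=\theta n\text{ and }H=\eps m_n\ge c\ell. \]
By Lemma~\ref{l.holder} and \eqref{e.record}, there is $\vartheta>0$ such that with probability at least $\eps/2$ we have $v_\ell\le-2H$ on some disc $B_{\vartheta\ell}(z)\subset B_\ell$.

For $p\in\R^2$, call a translate $B$ of $B_\ell$ a \emph{$p$-trap} if it contains a disc $B_{\vartheta\ell}(z)$ on which every solution $v$ on $B$ satisfies
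\[ v-p\cdot x\le\max_{\partial B}(v-p\cdot x)-H. \]
This event depends only on the heights in $B$ and on $p$ modulo $\Z^2$. By Lemma~\ref{l.compare} with $q=p\cdot x$, its probability is at least $\eps/3$ for all $p$ once $n$ is large.

Choose a set $\mathcal N$ such that every point of $\R^2$ is within $H/16\ell$ of $\mathcal N+\Z^2$. Since $H\ge c\ell$, its size can be bounded independently of $n$. Let $\delta>0$ be a small absolute constant, to be fixed in Step 4. By independence of disjoint discs, there is $k\ge2$, independent of $n$, such that with probability at least $1-\delta$ the disc $B_{k\ell}$ contains the closure of a $p$-trap for every $p\in\mathcal N$. Call this event $\mathcal E$. Set
\[ \kappa=\kappa_0H/\ell^2,\qquad\ell'=\theta'\ell, \]
where $\kappa_0>0$ and $\theta'\in2^{\Z}$ are small, depending only on $k$ and $\vartheta$.

\emph{Step 3: dips prevent touching.} Let $v$ be a solution on $B_{10k\ell}$. Suppose $q$ is a quadratic with Hessian $\kappa I$ such that $v\le q$ on $\bar B_{10k\ell}$ and $v(y)=q(y)$ for some $y\in B_\ell$. We claim that on $\mathcal E$,
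\begin{equation}\label{e.claim}
\max_{B_{5k\ell}}K^+_{\ell'}\ge c'H,
\end{equation}
where $c'>0$ does not depend on $n$.

Choose $p\in\mathcal N+\Z^2$ within $H/16\ell$ of $\nabla q(0)$. For small $\kappa_0$ we have $|\nabla q-p|\le H/8\ell$ for $|x|\le k\ell$. So $q-p\cdot x$ oscillates by at most $H/2$ on the closure of a $p$-trap. Therefore $v\le q-H/2$ on some disc $B_{\vartheta\ell}(z)\subset B_{k\ell}$. Let
\[ \psi(x)=\frac{\vartheta\ell H}4\Big(\frac1{|x-z|}-\frac1{4k\ell}\Big). \]
The function $v-q+\psi$ is positive at $y$. It is nonpositive for $\vartheta\ell/2\le|x-z|<\vartheta\ell$ and for $|x-z|\ge4k\ell$. So its maximum over $\{|x-z|\ge\vartheta\ell/2\}$ is attained at a point $x$ with $\vartheta\ell\le|x-z|<4k\ell$. At this point the Hessian of $q-\psi$ has eigenvalues $\kappa-2b$ and $\kappa+b$, where
\[ b=\frac{\vartheta\ell H}{4|x-z|^3}\ge\frac{\vartheta H}{256k^3\ell^2}\ge10\kappa \]
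for small $\kappa_0$. For small $\theta'$ the function $q-\psi$ is thus a barrier at $x$ of scale $\ell'$, and \eqref{e.barrier} gives \eqref{e.claim}.

Let $\mathcal B$ be the event that $\mathcal E$ fails or \eqref{e.claim} holds. By \eqref{e.nocaps}, $\PP(\mathcal B)\le\delta+o(1)$.

\emph{Step 4: counting slopes.} Let $v$ be a solution on a finite set $\Lambda\supset B_{30k\ell}$, and put $w=v-\frac\kappa2|x|^2$. Let $P$ be the set of $p$ for which $w-p\cdot x$ attains its maximum over $\bar\Lambda$ at a point of $B_{\ell/2}$. By Step 3, $P$ is empty off $\mathcal B$. We now bound its diameter.

Let $p\ne p'$ belong to $P$, with maxima at $y$ and $y'$, and put $\sigma=|p-p'|$. Write $z=x-y$ in orthonormal coordinates whose first axis is along $p-p'$. The two maximum properties and $|y-y'|\le\ell$ give
\[ w(x)-w(y)-\tfrac12(p+p')\cdot z\le\sigma\ell-\tfrac\sigma2|z_1|. \]
Let $r=13\ell$, and subtract $\frac\sigma{12r}(z_2^2-2z_1^2)$ from the left side. The result vanishes at $z=0$. For $r\le|z|\le2r$ it is at most $\sigma\ell-\frac{\sigma}{12r}|z|^2<0$. So its maximum over $|z|\le2r$ is attained where $|z|<r$. At that point $v$ is touched from above by a quadratic with Hessian $\kappa I+\frac\sigma{6r}\operatorname{diag}(-2,1)$. If $\sigma/6r\ge10\kappa$, this Hessian is admissible in the definition of $K_\ell^+$ and has norm at least $\sigma/6r$. In all cases $\sigma\le C(\kappa\ell+\ell^{-1}\max_{B_{14\ell}}K^+_\ell)$. Hence
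\[ \area P\le X:=C\Big(\kappa\ell+\ell^{-1}\max_{B_{14\ell}}K_\ell^+\Big)^2\one_{\mathcal B}, \]
with $C$ absolute. The variable $X$ depends on finitely many heights and not on $v$. Since $\kappa\ell^2=\kappa_0\eps m_n$, \eqref{e.nocaps} gives
\[ \EE X\le(C\delta+o(1))\,\kappa^2\ell^2 . \]
Fix $\delta$, and then one scale $n$ in our subsequence, so that $\EE X<\frac{\kappa^2}{256}(\ell/4)^2$.

Now let $N\to\infty$ through all integers. Tile $\Z^2$ by squares $Q$ of side $\ell/4$, each contained in a translate of $B_{\ell/2}$. For each square away from a boundary layer of bounded width, $\area P_N(Q)$ is at most the corresponding translate of $X$. The boundary layer contributes $O(N)$ in expectation, by the first part of Lemma~\ref{l.abp}. By the law of large numbers, $\area P_N(B_N)<\pi\kappa^2N^2/256$ with probability tending to $1$. By Lemma~\ref{l.abp}, $\mu$ is subcritical.
\end{proof}

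\section{Computability and finite graphs}

\begin{prop}\label{p.sharp}
If $\mu$ is flat, then $\mu_t$ is subcritical for $t<t_c(\mu)$ and supercritical for $t>t_c(\mu)$.
\end{prop}

\begin{proof}
The first claim is Proposition~\ref{p.main}. For the second, let $\eta$ be the real field at $t_c$, which explodes by Theorem~\ref{main}. Let $\eps=t-t_c$, and let $v$ be the function $v_n$ for $\eta+\eps$. Apply Proposition~\ref{p.round} to $h=\frac\eps8(n^2-|x|^2)$. On $\Omega_n$ we have $e\ge-\eps$, so $v-f$ is a supersolution for $\eta'$. If $v'$ is the function $v_n$ for $\eta'$, then \eqref{e.comp} gives $v\ge v'+h-O(n)$ on $B_n$. By Lemma~\ref{l.bowl}, $n^{-2}\min v'\to0$ in probability. So $v\ge\eps n^2/16$ on $B_{n/2}$ with probability tending to $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.alg}]
For given heights, $v_\ell$ can be found by a finite search among the integer functions between $G_\ell(s-3)$ and $G_\ell s$. So the left side of \eqref{e.crit} is a rational number that can be computed from $\mu$. Enumerate the pairs $(\ell,\kappa)$. Report ``stabilizes'' if \eqref{e.crit} holds, and ``explodes'' if it holds for $-v_\ell$. By Proposition~\ref{p.crit} any answer is correct. By Proposition~\ref{p.sharp} an answer is reached if $\mu$ is flat and $t_c(\mu)\ne0$. A flat law that stabilizes has $t_c(\mu)>0$ by Theorem~\ref{main}. Running the algorithm in parallel on $\mu_t$ for all rational $t$ produces upper and lower bounds that converge to $t_c(\mu)$.
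\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.torus}]
Let $n=\lfloor N/4\rfloor$, and cover the torus by a bounded number of discs $B_{n/2}(x_i)$. Let $v^i$ be the solution on $B_n(x_i)$ with zero boundary values.

If the law is subcritical, then with probability tending to $1$ we have $v^i<0$ on $B_{n/2}(x_i)$ for every $i$. Set $f(x)=\min\{v^i(x):x\in\bar B_n(x_i)\}$. Since $f(x)<0$, the minimum is attained by some $i$ with $x\in B_n(x_i)$, and then $\Delta f(x)\le\Delta v^i(x)$. So $f$ is a supersolution on the torus, and the sandpile stabilizes.

If the law is supercritical, then with probability tending to $1$ we have $v^i>0$ on $B_{n/2}(x_i)$ for every $i$. A supersolution on the torus with minimum $0$ would dominate every $v^i$ by \eqref{e.comp}, and so would be positive everywhere. Hence there is no supersolution. With Proposition~\ref{p.sharp}, this proves the first assertion.

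For large $h$, the law $\nu^\rho=\mathrm{Poisson}(h+\rho)-h$ is flat for all $\rho\ge-1$. It is continuous and stochastically increasing in $\rho$. Let $\rho_c(h)\in[0,3]$ be the supremum of the $\rho$ for which it stabilizes. For $-1\le\rho<\rho_c(h)$ it is subcritical by Proposition~\ref{p.main}, and at $\rho_c(h)$ it explodes by Theorem~\ref{main}. For $\rho>\rho_c(h)$ it dominates $(\nu^{\rho_c(h)})_\eps$ for some $\eps>0$, so it is supercritical by Proposition~\ref{p.sharp}.

Finally, after a Poisson number of drops with mean $(h+\rho)N^2$, the heights before toppling are i.i.d.\ with law $\nu^\rho$, and their average tends to $\rho$ in probability. Stabilizability is monotone in the heights and is unaffected by toppling. So the threshold density converges in probability to $\rho_c(h)$.
\end{proof}

\end{document}
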